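\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\eps}{\varepsilon}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diam}{diam}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thma}{Theorem~A}
\newtheorem*{thmb}{Theorem~B}
\numberwithin{equation}{section}

\begin{document}

\title[Entire functions with Fej\'er gaps]{Growth along curves of entire functions with Fej\'er gaps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A non-constant entire function whose Taylor exponents satisfy $\sum 1/\lambda_k<\infty$ is known to be unbounded on every ray. Macintyre's conjecture of 1952 asserts that it is unbounded on every curve tending to infinity. We prove this conjecture, with no further hypothesis on the exponents. In fact, on any curve crossing an annulus of fixed modulus, the function attains a fixed fraction of its maximum modulus on the inner circle. We also show that the corresponding exponentials are incomplete on every arc, however irregular, and that a transcendental entire function with such gaps has a connected escaping set and no unbounded Fatou components. The proofs compare the monomial-like behaviour of the function with harmonic measure in a domain bounded by the curve. This comparison has a parallel in the work of Bergweiler, Rippon and Stallard on multiply connected wandering domains.
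\end{abstract}

\maketitle

\section{Introduction}

Let $(\lambda_k)$ be a strictly increasing sequence of positive integers. An entire function
\begin{equation}\label{series}
f(z)=a_0+\sum_{k=1}^\infty a_kz^{\lambda_k}
\end{equation}
is said to have {\it Fej\'er gaps} if
\begin{equation}\label{gap}
\sum_{k=1}^\infty \frac1{\lambda_k}<\infty .
\end{equation}
Non-constant functions of this kind resemble polynomials in several ways. Fej\'er~\cite{Fe} showed that they take every complex value, and Murai~\cite{Mu} showed that they have no finite deficient value. Their behaviour on rays is described by the following result of Macintyre~\cite{Ma}.

\begin{thma}
Every non-constant entire function of the form \eqref{series} is unbounded on the positive real axis if and only if \eqref{gap} holds.
\end{thma}

{\it Macintyre's conjecture} is that the real axis can be replaced here by an arbitrary curve tending to $\infty$. In particular, a non-constant function with Fej\'er gaps should have no finite asymptotic value; see \cite[Problem~2.11]{HL} and the survey~\cite{Ko}.

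The conjecture has been verified for many classes of exponents. K\"ovari~\cite{Kv} assumed an explicit lower bound on $\lambda_k$, and Pavlov~\cite{Pa} assumed that $\lambda_k/k$ is increasing. Korevaar and Dixon~\cite{KD} treated these cases by an interpolation method, whose scope was determined by Berndtsson~\cite{Be}. Their results (see also~\cite{DK}) cover all sequences for which
\begin{equation}\label{regular}
\lambda_k\ge k\psi(k),\;\;\text{where $\psi$ is positive and increasing and }\sum_k\frac1{k\psi(k)}<\infty.
\end{equation}
Nazarov~\cite{Na} obtained estimates for the minimum modulus which imply the conjecture when
\begin{equation}\label{loglog}
\sum_k\frac{\log\log\lambda_k}{\lambda_k}<\infty.
\end{equation}
Further results, involving a Levinson-type condition or a condition on the clustering of the exponents, are due to Gaisin \cite{Ga1,Ga2}. As far as we are aware, all earlier results on arbitrary curves need some hypothesis in addition to \eqref{gap}. The difficulty is caused by occasional long runs of exponents. For example, the integers in the intervals
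\[
\left[2^{2^m},\,2^{2^m}\left(1+\frac1{m\log^2m}\right)\right],\;\;m\ge2,
\]
satisfy \eqref{gap} but neither \eqref{regular} nor \eqref{loglog}.

Our main result proves Macintyre's conjecture in a quantitative form. We write $M(r,f)=\max_{|z|=r}|f(z)|$.

\begin{theorem}\label{main}
Let $(\lambda_k)$ be a strictly increasing sequence of positive integers satisfying \eqref{gap} and let $Q>1$. There exists $C>0$, depending only on $(\lambda_k)$ and $Q$, with the following property. If $f$ is an entire function of the form \eqref{series}, $r>0$ and $\gamma$ is a curve joining $\{z:|z|=r\}$ to $\{z:|z|=Qr\}$, then
\[
M(r,f)\le C\max_{z\in\gamma}|f(z)|.
\]
In particular, if $f$ is non-constant, then $f$ is unbounded on every curve tending to $\infty$ and has no finite asymptotic value.
\end{theorem}

{\it Remark}\;\;By Theorem~A, the hypothesis \eqref{gap} cannot be weakened for any sequence. Theorem~\ref{main} has no exceptional set of radii. It makes no assertion about the minimum modulus of $f$ on circles.

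Macintyre's conjecture is closely related to the problem of extending M\"untz's theorem from intervals to arcs; see~\cite{Ko}. Here one asks whether \eqref{gap} prevents the functions $e^{\lambda_ks}$, or the powers $z^{\lambda_k}$, from spanning the space $C(\gamma)$ of continuous functions on an arc $\gamma$. This was proved for analytic arcs by Malliavin and Siddiqi~\cite{MS} and for arcs of bounded slope by Korevaar and Zeinstra~\cite{KZ}. For general arcs it was known under conditions such as \eqref{regular}. We show that no restriction is needed on either the arc or the exponents.

\begin{theorem}\label{muntz}
Let $(\lambda_k)$ be a strictly increasing sequence of positive real numbers satisfying \eqref{gap} and let $\gamma\subset\C$ be a continuum with more than one point. Then none of the functions $e^{\lambda_ks}$ lies in the closed linear span of the others in $C(\gamma)$, and these functions do not span a dense subspace of $C(\gamma)$.
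\end{theorem}

The statement for powers on an arc follows by taking logarithms on a small subarc that avoids $0$.

Theorem~\ref{main} also has consequences for the iterates $f^n$. The {\it Fatou set} of $f$ is the set where these form a normal family, and the {\it escaping set} is $I(f)=\{z:f^n(z)\to\infty\}$. Wang~\cite{Wa} showed that certain gap conditions force all components of the Fatou set to be bounded, and asked whether Fej\'er gaps suffice. The next result answers this question. We denote by $M^n(r,f)$ the $n$th iterate of $r\mapsto M(r,f)$. A connected set is a {\it spider's web} if it contains the boundaries of an increasing sequence of bounded simply connected domains whose union is $\C$.

\begin{theorem}\label{dynamics}
Let $f$ be a transcendental entire function with Fej\'er gaps.
\begin{itemize}
\item[(a)] If $Q>1$ and $r$ is sufficiently large, then every curve joining $\{z:|z|=r\}$ to $\{z:|z|=Qr\}$ contains a point $z$ such that
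\[
M^n(r,f)\le|f^n(z)|\le QM^n(r,f),\;\;\text{for }n\in\N.
\]
\item[(b)] The set $I(f)$ is a spider's web and all components of the Fatou set of $f$ are bounded.
\end{itemize}
\end{theorem}

These three theorems are deduced from one estimate in logarithmic coordinates. By an {\it exponential sum} we mean a finite sum $F(s)=\sum a_ke^{\lambda_ks}$. The estimate says that a bound for $F$ on a continuum extends to a half-strip on its left.

\begin{theorem}\label{strip}
Let $(\lambda_k)$ be as in Theorem~\ref{muntz}, let $0<\kappa\le1/2$ and let $h>0$. There exists $C>0$, depending only on $(\lambda_k)$, $\kappa$ and $h$, with the following property. Let $|\theta|=1$, $\re\theta\ge\kappa$ and $s_0\in\C$, and put
\[
Y(s)=\im\left(\overline\theta(s-s_0)\right).
\]
Let $\gamma$ be a continuum that meets both $\{Y>2h\}$ and $\{Y<-2h\}$. If $|Y(s)|<h$ and the half-line $\{s-x\theta:x\ge0\}$ does not meet $\gamma$, then
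\[
|F(s)|\le C\max_\gamma|F|,\;\;\text{for every exponential sum }F.
\]
\end{theorem}

The proof has a parallel in the study of multiply connected wandering domains by Bergweiler, Rippon and Stallard~\cite{BRS}. They describe the normalised logarithm of $|f^n|$ on such a domain in two ways. Harnack's inequality and the convexity of the maximum modulus show that $f^n$ behaves like a monomial, so that its size is governed by $|z|$ \cite[Theorems~3.1 and~3.2]{BRS}. In the limit, the same quantity is also related to harmonic measure \cite[Theorem~1.6]{BRS}.

We compare the corresponding two descriptions of $\log|F|$ in a domain bounded by $\gamma$. The estimates in \cite{BRS} require omitted values, which we do not have. Instead we use the condition that $F$ is almost annihilated by the differential operator which annihilates the first $k$ exponentials. Where this holds, $\log|F|$ increases with $\re s$ up to an error $O(k)$, whereas harmonic measure forces it to decrease towards $\gamma$. In a long channel these two properties are compatible only if $\log|F|$ decays far faster than harmonic measure alone would predict. This extra decay allows us to follow a hyperbolic geodesic through any irregularities of $\gamma$, and so to dispense with regularity of the exponents.

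Two further ingredients are classical. Differential operators of this type are a standard tool for exponential sums; see~\cite{Sc}, for example. The choice of a level at the start of Section~4 is a form of Borel's growth lemma, used as in Domar's proof~\cite{Do} of Levinson's $\log\log$ theorem.

The paper is organised as follows. Section~2 contains local estimates for exponential sums, and in Section~3 we make the comparison with harmonic measure. Theorem~\ref{strip} is proved in Section~4. We deduce Theorems~\ref{main} and~\ref{muntz} in Section~5, and Theorem~\ref{dynamics} in Section~6.

\section{Properties of exponential sums}

In Sections 2--4 we fix $(\lambda_k)$ and $\kappa$ as in Theorem~\ref{strip}. A {\it direction} is a number $\theta$ with $|\theta|=1$ and $\re\theta\ge\kappa$. Thus $1$ and $e^{\pm i\pi/4}$ are directions. We write $D(s,\rho)$ for the open disc with centre $s$ and radius $\rho$ and, if $D=D(s,\rho)$, we put $cD=D(s,c\rho)$.

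For an exponential sum $F$ we define
\begin{equation}\label{Fk}
F_0=F\quad\text{and}\quad F_k=F_{k-1}-\frac{F_{k-1}'}{\lambda_k},\;\;\text{for }k\in\N.
\end{equation}
Then $F_k$ involves none of the first $k$ exponentials, so $F_k\equiv0$ for large $k$. The natural length scale associated with $F_k$ is
\[
\beta(k)=\max_{1\le i\le k}\frac{i^2}{k\lambda_i}.
\]
Put $k_j=4^j$, for $j\in\Z$. Since $i^2/\lambda_i\le2\sum_{l\le i}l/\lambda_l$, we have
\begin{equation}\label{betasum}
\sum_{j=0}^\infty\beta(k_j)\le2\sum_{l=1}^\infty\frac l{\lambda_l}\sum_{k_j\ge l}\frac1{k_j}\le\frac83\sum_{l=1}^\infty\frac1{\lambda_l}<\infty.
\end{equation}
This is the only use of \eqref{gap} in the proof of Theorem~\ref{strip}.

\begin{lemma}\label{cauchy}
Let $k\in\N$. If $\log|F|\le U$ in $D(s,\rho)$, where $\rho\ge\beta(k)$, then
\[
\log|F_l(s)|\le U+\pi k,\;\;\text{for }0\le l\le k.
\]
\end{lemma}

\begin{proof}
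We apply Cauchy's estimate $l$ times, reducing the radius by $\rho/k$ each time. At the $i$th step the bound is multiplied by at most $1+k/(\rho\lambda_i)\le1+k^2/i^2$. The result follows because
\[
\prod_{i=1}^\infty\left(1+\frac{k^2}{i^2}\right)=\frac{\sinh\pi k}{\pi k}\le e^{\pi k}.\qedhere
\]
\end{proof}

The next lemma expresses the monomial-like behaviour that we need. With $l=0$, it says that if $F_k$ is small on a segment, then $|F|$ at the left end is controlled by $|F|$ near the right end, whatever the length of the segment. We put $C_0=\pi+\log(6/\kappa)$.

\begin{lemma}\label{monotone}
Let $q=s+x\theta$, where $x\ge0$ and $\theta$ is a direction, and let $0\le l<k$. Suppose that $\log|F|\le U$ in $D(q,\rho)$, where $\rho\ge\beta(k)$, and that $\log|F_k|\le V$ on the segment $[s,q]$. Then
\[
\log|F_l(s)|\le C_0k+\max\left\{U-\tfrac12\kappa\lambda_{l+1}x,\;V\right\}.
\]
\end{lemma}

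\begin{proof}
Put $\mu=\frac12\kappa\lambda_{l+1}$ and, for $0\le t\le x$, let
\[
g_i(t)=F_i(q-t\theta)\quad\text{and}\quad w(t)=e^{U+\pi k-\mu t}+e^V.
\]
By \eqref{Fk}, we have $g_{i-1}'=-\theta\lambda_i(g_{i-1}-g_i)$, so
\[
g_{i-1}(t)=e^{-\theta\lambda_it}g_{i-1}(0)+\theta\lambda_i\int_0^te^{-\theta\lambda_i(t-\tau)}g_i(\tau)\,d\tau.
\]
Suppose that $l<i\le k$ and that $|g_i|\le cw$, where $c\ge1$. The first term on the right has modulus at most $w(t)$, by Lemma~\ref{cauchy}. Also, $w(\tau)\le e^{\mu(t-\tau)}w(t)$ for $\tau\le t$, and $\mu\le\frac12\kappa\lambda_i$. Hence
\[
|g_{i-1}(t)|\le w(t)+\frac{c\lambda_i}{\kappa\lambda_i-\mu}\,w(t)\le\frac{3c}\kappa\,w(t).
\]
Since $|g_k|\le w$, we obtain $|g_l(x)|\le(3/\kappa)^kw(x)$, which gives the result.
\end{proof}

Now let $A_1$, $A_2$ and $K_1$ be positive constants, to be fixed in Section~3, such that
\begin{equation}\label{constants}
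A_2\ge2(A_1+\pi)+4C_0\quad\text{and}\quad K_1\ge\frac{32}\kappa(A_1+A_2+C_0).
\end{equation}
For $j\ge0$, we say that a disc $D$ is {\it $j$-good} if
\[
\log|F_{k_j}(s)|\le-A_2k_j,\;\;\text{for }s\in D.
\]
Any disc contained in a $j$-good disc is $j$-good. We can also enlarge a good disc, at the cost of lowering $j$.

\begin{lemma}\label{step}
Let $j\ge1$ and let $D$ be a $j$-good disc of radius $\rho\ge K_1\beta(k_j)$. If $\log|F|\le A_1k_j$ in $10D$, then $2D$ is $(j-1)$-good.
\end{lemma}

\begin{proof}
Put $k=k_j$ and $l=k/4$. By Lemma~\ref{cauchy}, we have $\log|F_k|\le(A_1+\pi)k$ in $9D$. Hence, by Hadamard's three circles theorem,
\[
\log|F_k|\le\tfrac12(A_1+\pi-A_2)k\;\;\text{in }3D.
\]
Also, $\lambda_{l+1}\rho\ge K_1\lambda_l\beta(k)\ge K_1k/16$. For $s\in2D$, Lemma~\ref{monotone} with $q=s+\rho$ therefore gives
\[
\log|F_l(s)|\le C_0k+\max\left\{A_1-\frac{\kappa K_1}{32},\;\frac{A_1+\pi-A_2}2\right\}k\le-\frac{A_2k}4,
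\]
by \eqref{constants}.
\end{proof}

\section{Properties of sums which are small on the boundary of a domain}

We shall apply Lemma~\ref{step} to a chain of discs along a hyperbolic geodesic, and we begin by describing this chain. The standard results on conformal maps, extremal length and harmonic measure that we use can be found in \cite{Ah,Po,Ra}.

By Koebe's distortion theorem, we can fix an integer $H\ge80$ such that every conformal map $\varphi$ of the strip
\[
S=\{\zeta:|\im\zeta|<H\}
\]
into $\C$ satisfies
\begin{equation}\label{koebe}
\frac34\le\left|\frac{\varphi'(\zeta)}{\varphi'(t)}\right|\le\frac43,\;\;\text{for }t\in\R\text{ and }|\zeta-t|\le1.
\end{equation}
Given such a map, we put, for $n\in\Z$ and $t\in\R$,
\[
\rho_n=2|\varphi'(n)|,\qquad D_n=D(\varphi(n),\rho_n),
\]
\[
S_n=\{\zeta\in S:\re\zeta>n-H\},\qquad I_t=\varphi(\{\zeta\in S:\re\zeta=t\}).
\]

\begin{lemma}\label{geometry}
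There exist absolute constants $C_1>1$ and $L\in\N$, with $L>H$, such that, for all $\varphi$ as above and all $n\in\Z$,
\begin{itemize}
\item[(a)] $\frac12\rho_n\le\rho_{n+1}\le2\rho_n$, $\;D_{n+1}\subset2D_n\;$ and $\;10D_n\subset\varphi(S_n)$;
\item[(b)] there exists $t\in(n-1,n)$ such that the crosscut $\sigma_n=I_t$ lies in $C_1D_n$;
\item[(c)] if
\begin{equation}\label{long}
\rho_i\ge\tfrac12\rho_n,\;\;\text{for }n\le i\le n+L,
\end{equation}
then there exists $t\in(n,n+L-H)$ such that $I_t$ does not meet $2C_1D_n$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) follows from \eqref{koebe} and Koebe's one-quarter theorem. These also show that if $|t-n|\le1$, then $I_t$ meets $D_n$ and $\diam I_t\ge\rho_n$. Note that, for any interval $E$, the curve family $\{I_t:t\in E\}$ has modulus $|E|/(2H)$.

If (b) fails, then each $I_t$ with $n-1<t<n$ crosses the annulus $C_1D_n\setminus\overline{D_n}$, so $1/(2H)\le2\pi/\log C_1$. Thus (b) holds with $C_1=e^{5\pi H}$.

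If \eqref{long} holds and the conclusion of (c) fails, then each $I_t$ with $n<t<n+L-H$ has length at least $\rho_n/2$ inside $4C_1D_n$. Using the Euclidean metric on this disc, we obtain $(L-H)/(2H)\le64\pi C_1^2$. Thus (c) holds if $L$ is large enough.
\end{proof}

We now fix
\begin{equation}\label{N}
N=4L^2,\qquad\delta=\tfrac12\,4^{-N}\qquad\text{and}\qquad A_1=C_0/\delta.
\end{equation}
For an exponential sum $F$ we write
\[
U_n=\sup_{\zeta\in S_n}\log|F(\varphi(\zeta))|,
\]
so that $(U_n)$ is non-increasing. Moving $L$ steps along the chain by Lemma~\ref{step} lowers $j$ by $L$. The following theorem shows that, when \eqref{long} holds, the bound for $\log|F|$ improves by the much larger number $N$ of levels.

\begin{theorem}\label{gain}
The constants $A_2$ and $K_1$ can be chosen, depending only on $\kappa$, so that \eqref{constants} and the following statement hold. Let $n\in\Z$ and $m\ge0$, and suppose that
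\begin{itemize}
\item[(i)] $U_n\le A_1k_m$, and $\limsup\log|F\circ\varphi|\le0$ at each point of the two horizontal sides of $S_n$;
\item[(ii)] $D_n$ is $m$-good and $\rho_n\ge K_1\beta(k_m)$;
\item[(iii)] condition \eqref{long} holds.
\end{itemize}
Then $U_{n+L}\le A_1k_{m-N}$.
\end{theorem}

\begin{proof}
We may assume that $n=0$. Put $k=k_m$ and let $\omega$ denote the harmonic measure of the vertical side of the half-strip $S_0$. By (i) and the extended maximum principle,
\[
\log|F\circ\varphi|\le A_1k\,\omega\;\;\text{in }S_0.
\]
There are absolute constants $\tau\in(0,1)$ and $\ell>1$ such that $\omega(\zeta)\le\delta$ whenever $\re\zeta\ge-2$ and either $|\im\zeta|\ge H-2\tau$ or $\re\zeta\ge\ell-1$. At all such points,
\begin{equation}\label{edge}
\log|F(\varphi(\zeta))|\le\delta A_1k.
\end{equation}
Let
\[
X=\{\zeta:-1\le\re\zeta\le\ell,\ |\im\zeta|\le H-\tau\}
\]
and let $X'$ be the open $(\tau/2)$-neighbourhood of $X$.

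We first show that $F_k$ is small throughout $\varphi(X)$. By Koebe's theorems, there is an absolute constant $c>0$ such that
\begin{equation}\label{inner}
\varphi(D(\zeta,\tau/2))\supset D(\varphi(\zeta),c\rho_0),\;\;\text{for }\zeta\in X'.
\end{equation}
If $K_1\ge1/c$, then $c\rho_0\ge\beta(k)$, so Lemma~\ref{cauchy} gives $\log|F_k|\le(A_1+\pi)k$ in $\varphi(X')$. The disc $\Delta=\{\zeta:|\zeta|\le1/2\}$ is mapped into $D_0$, where $\log|F_k|\le-A_2k$. By Harnack's inequality, the harmonic measure of $\partial\Delta$ in $X'\setminus\Delta$ is bounded below on $X\setminus\Delta$ by an absolute constant $\omega_0>0$. We choose $A_2\ge(A_1+\pi)/\omega_0$ and then $K_1\ge1/c$, so that \eqref{constants} holds. The two constants theorem now gives
\begin{equation}\label{tail}
\log|F_k|\le0\;\;\text{on }\varphi(X).
\end{equation}

By (iii) and Lemma~\ref{geometry} part (c), there exists $t\in(0,L-H)$ such that $I_t$ does not meet $2C_1D_0$. We claim that
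\begin{equation}\label{oncut}
\log|F(s)|\le2\delta A_1k,\;\;\text{for }s\in I_t.
\end{equation}
If $s\notin\varphi(X)$, then this follows from \eqref{edge}. So suppose that $s\in\varphi(X)$. The disc $C_1D_0$ subtends an angle of at most $\pi/3$ at $s$. Hence one of the two half-lines $\{s+xe^{\pm i\pi/4}:x\ge0\}$ misses this disc, and so misses $\sigma_0$. Let $[s,q]$ be the longest initial segment of this half-line that lies in $\varphi(X)$. Since $[s,q]$ does not cross $\sigma_0$, the point $\varphi^{-1}(q)$ lies on the top, bottom or right side of $X$. By \eqref{edge} and \eqref{inner}, we have $\log|F|\le\delta A_1k$ in $D(q,c\rho_0)$. Therefore, by \eqref{tail} and Lemma~\ref{monotone} with $l=0$,
\[
\log|F(s)|\le C_0k+\delta A_1k=2\delta A_1k.
\]
This proves \eqref{oncut}.

By (i) and the extended maximum principle, the same bound holds for $F\circ\varphi$ in $\{\zeta\in S:\re\zeta>t\}$, which contains $S_L$. Since $2\delta k_m=k_{m-N}$, the proof is complete.
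\end{proof}

\section{Proof of Theorem~\ref{strip}}

We keep the constants of Section~3 and put
\[
K_2=2^{N+4}C_1K_1,\qquad K=2^{H+2}K_2\qquad\text{and}\qquad\eta=\frac1{2L}.
\]
For $j\ge0$, let
\[
\eps_j=\sum_{i=0}^\infty2^{-\eta|i-j|}\beta(k_i).
\]
Then $\eps_j\ge\beta(k_j)$ and $2^{-\eta}\le\eps_{j+1}/\eps_j\le2^\eta$, and $\sum\eps_j<\infty$ by \eqref{betasum}. Choose $j_*\ge0$ such that
\begin{equation}\label{jstar}
K\sum_{j\ge j_*}\eps_j\le\frac h2.
\end{equation}
We prove the theorem with $C=2\exp(A_1k_{j_*})$.

We may assume that $F\not\equiv0$ and that $\max_\gamma|F|=1/2$. Then $\gamma$ has a connected neighbourhood in which $|F|<1$ and which misses the half-line in the statement of the theorem. This neighbourhood contains a simple polygonal arc that is a crosscut of the strip $\Sigma=\{|Y|<2h\}$ joining its two sides. From now on $\gamma$ denotes this arc, so $|F|\le1$ on $\gamma$.

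Let $\Omega$ be the component of $\Sigma\setminus\gamma$ that contains $s_0-x\theta$ for large $x>0$. This is a Jordan domain in the Riemann sphere, and $F(s)\to0$ as $s\to\infty$ in $\Omega$. For $0<y<2h$, let $\Omega_y$ be the unbounded component of $\Omega\cap\{|Y|<y\}$ and put
\[
B(y)=\sup_{s\in\Omega_y}\log|F(s)|.
\]
The function $B$ is non-decreasing and bounded above. The point in the statement of the theorem lies in $\Omega_h$, so it is sufficient to show that $B(h)\le A_1k_{j_*}$.

Suppose that this is false. For $j\ge j_*$, put
\[
y_j=h+K\sum_{j_*<i\le j}\eps_i,
\]
so $y_j\le3h/2$. There is a largest $j_0\ge j_*$ such that
\begin{equation}\label{j0}
B(y_{j_0})>A_1k_{j_0}.
\end{equation}
Let $e_j=\max\{\eps_i:j_0\le i\le j\}$, for $j\ge j_0$, and let $e_j=e_{j_0}$, for $j<j_0$. Then
\begin{equation}\label{ej}
e_j\le e_{j+1}\le2^\eta e_j\quad\text{and}\quad Ke_j\le h/2,\;\;\text{for }j\in\Z.
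\end{equation}
Also, $e_j\ge\beta(k_i)$ for $j_0\le i\le j$, and $y_j\ge y_{j_0}+\frac12Ke_j$ for $j>j_0$.

Put $r=K_2e_{j_0}$. We follow each of the lines $\{Y=\pm(y_{j_0}+2r)\}$ from $\infty$ in the direction $\theta$, until we first reach a point $q^\pm$ at distance $r$ from $\gamma$. This gives two half-lines $R^\pm\subset\Omega$. They are at distance at least $r$ from $\gamma$, and at distance at least $h/2>r$ from $\partial\Sigma$.

Since $2r\le\frac14Ke_j$, the maximality of $j_0$ has the following consequence. If $j>j_0$ and $E$ is a connected subset of $\Omega$ that meets $R^+\cup R^-$, then
\begin{equation}\label{near}
\diam E<\tfrac14Ke_j\quad\text{implies that}\quad E\subset\Omega_{y_j}\;\text{ and }\;\log|F|\le A_1k_j\text{ on }E.
\end{equation}

The main part of the proof is the following lemma.

\begin{lemma}\label{descent}
Let $k=k_{j_0}$. Then
\[
\log|F_k(p)|\le\left(\tfrac14A_1+\pi\right)k,\;\;\text{for }p\in R^+\cup R^-.
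\]
\end{lemma}

\begin{proof}
Suppose that the inequality fails at a point $p$ of one of these half-lines, which we denote by $R$. Let $\varphi$ be the conformal map of $S$ onto $\Omega$ such that $\varphi(0)=p$ and $\varphi(\zeta)\to\infty$ as $\re\zeta\to-\infty$. By Carath\'eodory's theorem, $\varphi$ extends to a homeomorphism of the closures. We use the notation of Section~3.

For $n\le0$, the crosscut $\sigma_n$ separates $p$ from $\infty$ in $\Omega$, and so meets $R$. Since $\diam\sigma_n\le2C_1\rho_n$, we deduce that
\begin{equation}\label{lower}
\rho_n\ge\frac r{2C_1}=2^{N+3}K_1e_{j_0},\;\;\text{for }n\le0.
\end{equation}
In the same way, $\rho_n\ge h/(4C_1)$ for all sufficiently negative $n$. Since $\rho_0\ge\beta(k)$, our assumption about $p$ and Lemma~\ref{cauchy} show that
\begin{equation}\label{floor}
U_n\ge U_0>A_1k_{j_0-1},\;\;\text{for }n\le0.
\end{equation}

We claim that there exists $j\ge j_0$ such that
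\begin{equation}\label{goal}
D_0\text{ is $j$-good}\quad\text{and}\quad\rho_0\ge K_1e_j.
\end{equation}
This leads to a contradiction, as follows. If $j_0<i\le j$, then the disc $D(p,10K_1e_i)$ lies in $10D_0\subset\Omega$, and so $\log|F|\le A_1k_i$ there, by \eqref{near}. By Lemma~\ref{step} and downward induction, $D(p,K_1e_i)$ is $i$-good for $j_0\le i\le j$. In particular $\log|F_k(p)|<0$, contrary to our assumption.

To prove the claim, choose $J>j_0$ such that $F_{k_J}\equiv0$. Then every disc is $J$-good, so \eqref{goal} holds if $\rho_0>4K_1e_J$. Otherwise, since $h/(4C_1)>4K_1e_J$ by \eqref{ej}, there is a least $n_0\le0$ such that $\rho_{n_0}\le4K_1e_J$. By Lemma~\ref{geometry} part (a), we have $\rho_{n_0}>2K_1e_J$.

For $n_0\le n\le0$, let $j^*(n)$ be the largest integer $j\le J$ such that $2K_1e_j\le\rho_n$. This exists by \eqref{lower}. Define
\[
j(n_0)=J\quad\text{and}\quad j(n)=\min\{j(n-1)-1,\;j^*(n)\},\;\;\text{for }n_0<n\le0.
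\]
Thus
\begin{equation}\label{size}
\rho_n\ge2K_1e_{j(n)},\;\;\text{for }n_0\le n\le0.
\end{equation}
We call $n$ a {\it reset} if $j(n)=j^*(n)$. Then $n_0$ is a reset and, by \eqref{ej},
\begin{equation}\label{reset}
\rho_n\le4K_1e_{j(n)},\;\;\text{if $n$ is a reset}.
\end{equation}

First we estimate $U_n$ when $n$ is a reset. Put $j=j(n)$. By \eqref{lower} and \eqref{reset}, we have $e_j\ge2^{N+1}e_{j_0}$, and hence $j-N>j_0$. The crosscut $\sigma_{n-H}$ meets $R$ and
\[
\diam\sigma_{n-H}\le2^{H+1}C_1\rho_n\le2^{H+N+3}C_1K_1e_{j-N}<\tfrac14Ke_{j-N}.
\]
By \eqref{near}, this crosscut stays away from $\partial\Sigma$, and $\log|F|\le A_1k_{j-N}$ on it. So its endpoints lie on $\gamma$, and $\varphi(S_n)$ lies in the bounded Jordan domain enclosed by $\sigma_{n-H}$ and a subarc of $\gamma$. The maximum principle gives
\begin{equation}\label{Ureset}
U_n\le A_1k_{j(n)-N},\;\;\text{if $n$ is a reset}.
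\end{equation}
Taking $n=n_0$, we also see that $\varphi$ maps the horizontal sides of $S_{n_0}$ into $\gamma$. Thus the boundary condition in Theorem~\ref{gain} holds for all $n\ge n_0$.

Next we consider the indices between resets. Given $n$ with $n_0\le n\le0$, let $n^*\le n$ be the most recent reset, so that
\begin{equation}\label{linear}
j(i)=j(n^*)-(i-n^*),\;\;\text{for }n^*\le i\le n.
\end{equation}
Starting at $n^*$, we form consecutive blocks, each beginning where the previous one ends. If a block begins at $i$ and $\rho_l\ge\rho_i/2$ for $i\le l\le i+L$, then it ends at $i+L$ and is called {\it long}. Otherwise it ends at the first $l>i$ with $\rho_l<\rho_i/2$ and is called {\it short}. Suppose that $a$ long blocks and $b$ short blocks end at or before $n$, and put
\[
m(n)=j(n^*)-N(a+1).
\]
We show that
\begin{equation}\label{count}
m(n)\le j(n).
\end{equation}
Let $n'$ be the end of the last of these blocks, with $n'=n^*$ if there is none. Then $n'-n^*\le L(a+b)$ and, by Lemma~\ref{geometry} part (a),
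\[
\rho_{n'}\le2^{La-b}\rho_{n^*}.
\]
On the other hand, by \eqref{size}, \eqref{linear}, \eqref{ej} and \eqref{reset},
\[
\rho_{n'}\ge2K_1e_{j(n^*)}2^{-\eta(n'-n^*)}\ge2^{-1-(a+b)/2}\rho_{n^*}.
\]
Hence $b\le(2L+1)a+2$, and so
\[
n-n^*\le L(a+b+1)\le4L^2(a+1)=N(a+1).
\]
Together with \eqref{linear}, this gives \eqref{count}.

We now prove by induction that, for $n_0\le n\le0$,
\begin{equation}\label{induction}
U_n\le A_1k_{m(n)},\qquad m(n)\ge j_0\qquad\text{and}\qquad D_n\text{ is $j(n)$-good}.
\end{equation}
The second statement follows from the first, by \eqref{floor}. For $n=n_0$, the other two follow from \eqref{Ureset} and the choice of $J$. So let $n>n_0$ and assume that \eqref{induction} holds for all earlier indices.

If $n$ is a reset, then the first statement is \eqref{Ureset}. If $n$ is neither a reset nor the end of a long block, then $m(n)=m(n-1)$ and $U_n\le U_{n-1}$. In the remaining case $n$ is the end of a long block which begins at $i=n-L\ge n^*$, and $m(n)=m(i)-N$. The disc $D_i$ is $j(i)$-good, and $\log|F|\le A_1k_{m(i)}$ in $10D_i$, where $j_0\le m(i)\le j(i)$. By \eqref{size} and repeated use of Lemma~\ref{step}, the disc $D_i$ is $m(i)$-good. So Theorem~\ref{gain} applies and gives $U_n\le A_1k_{m(n)}$. This proves the first statement, and hence the second, in all cases.

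In particular, $j(n-1)>j(n)\ge j_0$, by \eqref{count}. By \eqref{size}, \eqref{count} and the inductive hypothesis, we can apply Lemma~\ref{step} to $D_{n-1}$. Since $D_n\subset2D_{n-1}$, it follows that $D_n$ is $(j(n-1)-1)$-good. Moreover,
\[
\rho_n\ge\tfrac12\rho_{n-1}\ge K_1e_{j(n-1)}\quad\text{and}\quad U_n\le A_1k_{j(n)}.
\]
So, if $j(n)<j(n-1)-1$, we can apply Lemma~\ref{step} repeatedly to $D_n$ until we find that it is $j(n)$-good. This completes the induction.

The case $n=0$ of \eqref{size}, \eqref{count} and \eqref{induction} gives \eqref{goal} with $j=j(0)$, and the lemma is proved.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{strip}]
It remains to contradict \eqref{j0}. Let $k=k_{j_0}$, let $q$ be one of the points $q^\pm$, and choose $z\in\gamma$ with $|z-q|=r$. Put $\rho=\frac1{10}Ke_{j_0+1}$. Then $D(z,\rho)\subset\Sigma$. Let $W$ be the component of $D(z,\rho)\setminus\gamma$ that contains $D(q,r)$. We have $W\subset\Omega$ and, by \eqref{near}, $\log|F|\le4A_1k$ in $W$.

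Since $\gamma$ joins $z$ to $\partial D(z,\rho)$, Beurling's projection theorem shows that the harmonic measure of $\partial W\setminus\gamma$ at $s\in W$ is at most $(4/\pi)\sqrt{|s-z|/\rho}$. For $s\in D(q,r)$ this is less than $1/16$, because $r/\rho\le10\cdot2^{-H-2}$. Hence
\begin{equation}\label{tip}
\log|F|\le\tfrac14A_1k\;\;\text{in }D(q,r).
\end{equation}
Now $r\ge\beta(k)$. By \eqref{tip}, Lemma~\ref{descent} and Lemma~\ref{monotone} with $l=0$,
\[
\log|F(s)|\le\left(C_0+\tfrac14A_1+\pi\right)k\le A_1k,\;\;\text{for }s\in R^+\cup R^-,
\]
since $A_1\ge4C_0$ and $C_0\ge\pi$.

Extend each half-line $R^\pm$ by the segment from $q^\pm$ to the corresponding point $z\in\gamma$. This gives crosscuts $\Gamma^\pm$ of $\Omega$ which join $\infty$ to $\gamma$ and lie in $\{\pm Y>y_{j_0}\}$, and on which $\log|F|\le A_1k$. The part of $\Omega$ between them is bounded by $\Gamma^+$, $\Gamma^-$ and a subarc of $\gamma$, and it contains $\Omega_{y_{j_0}}$. By the maximum principle, $B(y_{j_0})\le A_1k$. This contradicts \eqref{j0} and completes the proof.
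\end{proof}

\section{Proofs of Theorems~\ref{main} and~\ref{muntz}}

To prove Theorem~\ref{main}, we choose $\theta$ so close to vertical that the half-strip in Theorem~\ref{strip} contains a full period of the exponential function.

\begin{proof}[Proof of Theorem~\ref{main}]
By passing to a subcurve, we may assume that $\gamma$ lies in $\{z:r\le|z|\le Qr\}$. Let $\tilde\gamma$ be a lift of $\gamma$ under $z=e^s$. The endpoints $s_1,s_2$ of $\tilde\gamma$ satisfy $s_2-s_1=\log Q+it$, for some $t\in\R$. Put
\[
h=\tfrac18\log Q,\qquad\kappa=\min\{1/2,\,h/\pi\}\qquad\text{and}\qquad\theta=\kappa\pm i\sqrt{1-\kappa^2}.
\]
For one choice of sign,
\[
\left|\im\left(\overline\theta(s_2-s_1)\right)\right|=\kappa|t|+\sqrt{1-\kappa^2}\,\log Q>4h.
\]
So $\tilde\gamma$ satisfies the hypothesis of Theorem~\ref{strip} with $s_0=\frac12(s_1+s_2)$.

Let $x<\log r$. The line $\{\re s=x\}$ meets $\{|Y|<h\}$ in a segment of length $2h/\kappa\ge2\pi$. For $s$ on this segment, the half-line from $s$ in the direction $-\theta$ does not meet $\tilde\gamma$.

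Let $T$ be a Taylor polynomial of $f$. Then $F(s)=e^sT(e^s)$ is an exponential sum for the sequence $1,\lambda_1+1,\lambda_2+1,\ldots\,$, which also satisfies \eqref{gap}. By Theorem~\ref{strip},
\[
e^xM(e^x,T)\le CQr\max_\gamma|T|,
\]
where $C$ depends only on $(\lambda_k)$ and $Q$. Letting $x\to\log r$ and $T\to f$, we obtain the required inequality with the constant $CQ$.

A curve tending to $\infty$ crosses $\{z:r\le|z|\le Qr\}$ for all large $r$. If $f$ is bounded on such a curve, then $M(r,f)$ is bounded and so $f$ is constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{muntz}]
For at least one of $\theta=1$ and $\theta=e^{i\pi/4}$, the function $\im(\overline\theta s)$ is not constant on $\gamma$. So, by Theorem~\ref{strip}, there exist a disc $D(s,\rho)$ and a constant $C$ such that
\[
|F|\le C\max_\gamma|F|\;\;\text{in }D(s,\rho),
\]
for every exponential sum $F(s)=\sum a_ke^{\lambda_ks}$.

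Fix $l\in\N$. By \eqref{gap}, the product
\[
P(w)=\prod_{k\ne l}\left(1-\frac w{\lambda_k}\right)=\sum_{n=0}^\infty c_nw^n
\]
is an entire function of exponential type zero, so $\sum|c_n|\,n!\,\rho^{-n}<\infty$. Also, $P(\lambda_l)\ne0$ and
\[
\sum_{n=0}^\infty c_nF^{(n)}(s)=a_lP(\lambda_l)e^{\lambda_ls}.
\]
Cauchy's estimates now give $|a_l|\le C'\max_\gamma|F|$, with $C'$ independent of $F$. This proves the first statement. The second follows by applying the first to the sequence obtained by adjoining one more exponent.
\end{proof}

\section{Dynamics of functions with Fej\'er gaps}

Let $f$ be a transcendental entire function and let $R>0$ be such that $M(r,f)>r$ for $r\ge R$. We consider the closed set
\[
A_R(f)=\{z:|f^n(z)|\ge M^n(R,f),\text{ for }n\ge0\}
\]
and use the following result of Rippon and Stallard \cite[Theorems~1.4 and~1.5]{RS}.

\begin{thmb}
If the complement of $A_R(f)$ has a bounded component, then $A_R(f)$ and $I(f)$ are spiders' webs and $f$ has no unbounded Fatou components.
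\end{thmb}

\begin{proof}[Proof of Theorem~\ref{dynamics}]
We write $M(r)=M(r,f)$. The convexity estimate in \cite[Theorem~2.2]{BRS} states that $\log M(r^c)\ge c\log M(r)$, for $c>1$ and all $r$ larger than a constant depending only on $f$. Since $f$ is transcendental, it follows that
\[
\log\frac{M(\sqrt Q\,r)}{M(r)}\ge\frac{\log Q}{2\log r}\log M(r)\to\infty\;\;\text{as }r\to\infty.
\]
Apply Theorem~\ref{main} with $\sqrt Q\,r$ and $\sqrt Q$ in place of $r$ and $Q$. We find that, for large $r$, every curve joining $\{|z|=r\}$ to $\{|z|=Qr\}$ contains a point where $|f|\ge QM(r)$. It also contains a point where $|f|\le M(r)$. Hence it has a subcurve whose image lies in $\{M(r)\le|z|\le QM(r)\}$ and joins the two boundary circles of this annulus.

We start with a subcurve that lies in $\{r\le|z|\le Qr\}$ and repeat this argument with $r$ replaced by $M(r),M^2(r),\ldots\,$. This gives a nested sequence of compact parameter intervals, and any point of their intersection yields a point $z$ as in part (a).

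By part (a), if $R$ is large, then every curve joining $0$ to $\{|z|=QR\}$ meets $A_R(f)$. So the component of the open set $\C\setminus A_R(f)$ that contains $0$ is bounded, and part (b) follows from Theorem~B.
\end{proof}

\end{document}
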